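\documentclass[11pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmarginratio=1:1,top=32mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\CU}{\mathcal U}
\newcommand{\CC}{\mathcal C}
\newcommand{\CR}{\mathcal R}
\newcommand{\CW}{\mathcal W}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\spn}[1]{\langle #1\rangle}
\DeclareMathOperator{\ord}{ord}
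\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}
\title[Algebraic independence of hypergeometric $E$-functions]
{Algebraic independence of hypergeometric $E$-functions: the general case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give necessary and sufficient conditions on the parameters for an arbitrary
finite family of hypergeometric $E$-functions and their derivatives to be
algebraically independent. The equations may be inhomogeneous, reducible or
imprimitive, and nothing is assumed about their Galois groups. By the
Siegel--Shidlovskii theorem, the same conditions decide the algebraic
independence of the values at nonzero algebraic points. The main step shows that
Green's formula accounts for all the nonlinear relations between the integrals
which occur in reducible equations.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
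\tableofcontents

\section*{Introduction}

Let $q>p\geq 0$ be integers and $k:=q-p$. Let $a_1,\dots,a_p,b_1,\dots,b_q$ belong
to $\Q\setminus\Z_{\leq0}$, and let $\lambda\in\C^*$. The entire function
\begin{equation}\label{eq:F}
F(a;b;\lambda):=\sum_{n\geq0}\frac{(a_1)_n\cdots(a_p)_n}{(b_1)_n\cdots(b_q)_n}\,
\lambda^n\Big(\frac zk\Big)^{kn}
\end{equation}
satisfies a linear differential equation of order $q$ with constant right-hand
side. For algebraic $\lambda$, these are the \emph{hypergeometric $E$-functions}
of Siegel \cite{Si}. Given $r$ series \eqref{eq:F}, of orders $q_1,\dots,q_r$, we
consider the functions
\begin{equation}\label{eq:family}
F_i^{(j)},\qquad 1\leq i\leq r,\quad 0\leq j<q_i .
\end{equation}
The Siegel--Shidlovskii theorem \cite{Sh} reduces the algebraic independence of
their values to their own algebraic independence over $\C(z)$. It leaves the
problem of finding the parameters for which the latter holds.

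\medskip
\noindent\textbf{Aim of the paper.}
We solve this problem for all families and all parameters, see
Theorem~\ref{thm:main}. To each $F_i$ we attach finitely many \emph{symbols},
which are read off from its parameters modulo $\Z$. The functions
\eqref{eq:family} are algebraically independent unless the symbols reveal one of
four obstructions: a linear relation; a quadratic relation coming from Green's
formula; one of three product formulas, due to Kummer, Ramanujan and Henrici; or
a multiplicative relation between Wronskians.

For every family, independent or not, we also determine the transcendence degree
of \eqref{eq:family} over the field generated by its homogeneous constituents,
see Theorem~\ref{thm:degree}. When these constituents are themselves dependent,
we do not tabulate their transcendence degree.

\medskip
\noindent\textbf{Earlier results for one function.}
Siegel treated the Bessel functions, and many further cases are collected in
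\cite{Sh}. Salikhov studied the case of odd $k$ in \cite{Sa90}. For $p=0$, he
obtained a criterion when $k$ is even and prime to $3$ in \cite{Sa98}, and the
relations for $p=0$ and even $k$ are described in \cite{SV}. The Galois groups of
irreducible equations were studied by Beukers, Brownawell and Heckman \cite{BBH}
and classified by Katz \cite{Ka}; we rely on this classification. Boussel
\cite{Bo} investigated the Galois group of a single reducible operator.

\medskip
\noindent\textbf{Earlier results for several functions.}
Conditions for independence in arbitrary order are given in \cite{BBH,Ka}, see
also \cite{Ch}. The works closest to ours are those of Gorelov
\cite{Go13,Go16,Go21}, who obtains necessary and sufficient conditions for
collections of homogeneous and of inhomogeneous equations. As far as we know, the
existing criteria for families of arbitrary order all carry standing hypotheses
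on the parameters, such as irreducibility, and none covers every family.
Fischler and Rivoal \cite{FR} give an algorithm which finds the relations between
given $E$-functions. It decides each instance but does not provide conditions on
the parameters.

\medskip
\noindent\textbf{Why reducible equations matter.}
The primitive of a series \eqref{eq:F} is, up to a factor $z$, again such a
series, and one of its differences $a_i-b_j$ equals $-1$. Its equation is thus
reducible. These integrals satisfy nonlinear relations of their own. For instance,
the Bessel and Struve functions are linked by
\begin{equation}\label{eq:struve}
\int_0^zJ_0(t)\,dt=zJ_0+\frac{\pi z}{2}\big(J_1\mathbf H_0-J_0\mathbf H_1\big).
\end{equation}
A general criterion has to find all the identities of this kind.

The underlying system is block triangular. We treat it one isotypical level at a
time, asking which constant combinations of the right-hand sides admit a rational
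solution. This technique is due to Berman and Singer \cite{BS} and Bertrand
\cite{Be} and, for arbitrary block-triangular systems, to Dreyfus and Weil
\cite{DW}. In our situation the answer at each level is given by residues of
quotients of gamma functions, so it can be made uniform in the parameters.

\medskip
\noindent\textbf{Structure of the paper.}
In \S\ref{sec:galois} we introduce symbols and state the results of Katz that we
use. In \S\ref{sec:dec} we decompose a hypergeometric function into the functions
attached to its symbols and iterated integrals of those. The criterion is stated
in \S\ref{sec:crit} and tried on examples before we turn to its proof. The main
step is \S\ref{sec:unip}, which deals with the inhomogeneous equations and the
integrals. The homogeneous equations are handled in \S\ref{sec:hom}, and
\S\ref{sec:proof} concludes.

\section{Hypergeometric Equations and Their Galois Groups}\label{sec:galois}

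\subsection{The Base Field}
We use the derivation $\theta:=z\,d/dz$, and \emph{primitives} are taken with
respect to $\theta$. Our base field is $\K:=\bigcup_N\C(z^{1/N})$. It is algebraic
over $\C(z)$, so we may test algebraic independence over $\K$, and we may replace
$F^{(j)}$ by $\theta^jF$. Let $\Omega$ be the field of Puiseux series at $0$. The
element $\ell:=\log z$ is transcendental over $\Omega$, and $\Omega(\ell)$ has field
of constants $\C$. For $g\in\Omega$, we let $\spn g$ denote the $\K$-vector space
spanned by $1,g,\theta g,\theta^2g,\dots$ For complex numbers, $\equiv$ means
congruence modulo $\Z$.

\subsection{Differential Galois Theory}\label{sec:pv}
Our reference is \cite{PS}. The equations below have no singularity on $\C^*$ and
are regular singular at $0$, with rational exponents. Their Picard--Vessiot
extensions of $\K$ may therefore be taken in $\Omega(\ell)$. An algebraic function
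in such an extension is unramified over $\C^*$, so it lies in $\K$. Hence
\emph{all our Galois groups over $\K$ are connected}. By the Galois
correspondence, the differential field generated by solutions $y_1,\dots,y_s$ has
transcendence degree equal to the dimension of the orbit of $(y_1,\dots,y_s)$.

\begin{lemma}[Ostrowski, see \cite{Ko}]\label{lem:ost}
Let $K\subset K'$ be differential fields with constants $\C$, and let $Z\subset K'$
be a finite-dimensional $\C$-vector space with $\theta Z\subset K$. Then
$\trdeg_KK(Z)=\dim_\C Z/(Z\cap K)$.
\end{lemma}

\subsection{Symbols}
When $k$ is understood, we write $x:=(z/k)^k$, $\vartheta:=\theta/k=x\,d/dx$ and
$D:=\C[x^{\pm1}][\vartheta]$. The operator
\[
L(a;b;\lambda):=\prod_{j=1}^q(\vartheta+b_j-1)-\lambda x\prod_{i=1}^p(\vartheta+a_i)
\]
sends $F(a;b;\lambda)$ to the constant $\prod_j(b_j-1)$.

\begin{definition}
A \emph{symbol} is a triple $u=(A,B,\mu)$, where $\mu\in\C^*$ and $A,B$ are
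disjoint finite multisets in $\Q/\Z$, such that $|B|>|A|$ and no nonzero
translation of $\Q/\Z$ preserves both $A$ and $B$. We set $q_u:=|B|$,
$k_u:=|B|-|A|$ and $\mu_u:=\mu$. We call $u$ \emph{homogeneous} if $0\in B$.
For $\gamma\in\Q\cap[0,1)$, the symbols
\[
u+\gamma:=(A+\gamma,B+\gamma,\mu)\quad\text{and}\quad
u^\gamma:=(\gamma-A,\gamma-B,(-1)^{k_u}\mu)
\]
are said to be, respectively, \emph{parallel} and \emph{opposite} to $u$.
\end{definition}

In both cases, $\gamma$ is determined by the two symbols. Note that
$(u^\gamma)^\gamma=u$, and that two symbols opposite to $u$ are parallel.

Lifting $A$ and $B$ to $(0,1]$, we define $f_u:=F(A;B;\mu)$ and $L_u:=L(A;B;\mu)$.
The constant $\rho_u:=L_uf_u$ vanishes exactly when $u$ is homogeneous. Let
$M_u:=\K[\theta]/\K[\theta]L_u$, let $V_u\subset\Omega(\ell)$ be the solution space
of $L_u$, and let $G_u$ be its Galois group over $\K$.

For each $\xi$ with $\xi^k=\mu$, the operator $L_u$ has a formal solution at infinity
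\begin{equation}\label{eq:formal}
e^{\xi z}z^\sigma h(1/z),\qquad h\in1+X\C[[X]],\qquad
\sigma=\sum a_i-\sum b_j+\frac{k+1}2 .
\end{equation}
The remaining $q-k$ formal solutions have no exponential factor. We say that the
\emph{frequencies} of $M_u$ are these $\xi$, each once, and $0$, taken $q-k$ times.
Their sum is
\[
\tau_u:=\mu\ \text{ if }k_u=1,\qquad \tau_u:=0\ \text{ if }k_u\geq2,
\]
and the Wronskian of $L_u$ is $e^{\tau_uz}$ times a rational power of $z$.

\begin{proposition}[Katz \cite{Ka}, \S\S3.2--3.3, Theorem 3.7.1, \S3.5 and
Theorem 3.6]\label{prop:katz}\leavevmode
\begin{enumerate}
\item If no $a_i-b_j$ is an integer, then $D/DL(a;b;\lambda)$ is simple. Two such
modules are isomorphic if and only if they have the same $\lambda$ and the same
multisets $a$ and $b$ modulo $\Z$.
\item An irreducible connection of rank $q$ on $\Gm$, regular singular at $0$ and
with all slopes $1/q$ at $\infty$, is isomorphic to $D/DL(\varnothing;b;\lambda)$ for
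some $b\in\C^q$ and $\lambda\in\C^*$.
\item Let $u$ be a symbol. Then $G_u$ acts irreducibly on $V_u$. If $k_u$ is odd, its
derived group is $\SL_q$. If $k_u$ is even, its derived group is $\SL_q$, $\Sp_q$ or
$\mathrm{SO}_q$, or else $k_u=6$ and it is one of the following: $G_2$ with $q=7$;
$\mathrm{Spin}_7$ or $\mathrm{PGL}_3$ with $q=8$; the image of $\SL_2^3$,
$\SL_2\times\Sp_4$, $\SL_2\times\SL_4$ or $\SL_3^2$ in the tensor product of the
standard representations.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{lem:iso}
Let $u$ and $v$ be symbols.
\begin{enumerate}
\item The module $M_u$ is simple and nontrivial, and $R\mapsto Rf_u$ identifies it
with $\spn{f_u}/\K$.
\item We have $M_v\simeq M_u$ if and only if $v$ is parallel to $u$, and
$M_v\simeq M_u^*$ if and only if $v$ is opposite to $u$.
\item Let $u_1,\dots,u_s$ be distinct homogeneous symbols parallel to $u$. The
induced isomorphisms $V_{u_i}\to V_u$ send the $f_{u_i}$ to linearly independent
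vectors.
\end{enumerate}
\end{lemma}

\begin{proof}
The module $M_u$ is simple by Proposition~\ref{prop:katz} and has a nonzero
frequency. The function $f_u$ is entire and is not a polynomial, so $f_u\notin\K$.
This gives (1).

We have $x^{-\gamma}L(a;b;\lambda)x^\gamma=L(a+\gamma;b+\gamma;\lambda)$. By
Proposition~\ref{prop:katz}(1), there is thus an isomorphism $V_{u+\gamma}\to V_u$
given by an operator in $x^\gamma D$. It maps power series in $x$ into
$x^\gamma\C((x))$, which proves (3). Conversely, let $M_v\simeq M_u$. The frequencies
show that $k_u=k_v$. The $\C$-line $\mathrm{Hom}(M_v,M_u)$ is stable under
$\mathrm{Gal}(\K/\C(x))$, so it is spanned by a rational power of $x$ times a matrix
over $\C(x)$. This matrix and its inverse have no pole on $\C^*$, and
Proposition~\ref{prop:katz}(1) shows that $u$ and $v$ are parallel. Finally, the
adjoint of $L(a;b;\lambda)$ is $\pm L(1-a;2-b;(-1)^k\lambda)$.
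\end{proof}

\section{Decomposition of a Hypergeometric Function}\label{sec:dec}

\subsection{Quotients of Gamma Functions}
Let $F=F(a;b;\lambda)$ and $\Gamma_F(s):=\prod_i\Gamma(a_i+s)/\prod_j\Gamma(b_j+s)$.
For $\varphi\in\C(s)\Gamma_F$, the series
$S_F(\varphi):=\sum_{n\gg0}\varphi(n)(\lambda x)^n$ is well defined modulo
$\C[x^{\pm1}]$, and we always consider it modulo that space. The map $S_F$ is
injective, $F$ is a nonzero multiple of $S_F(\Gamma_F)$, and
\begin{equation}\label{eq:mellin}
\vartheta S_F(\varphi)=S_F(s\varphi),\qquad
(\lambda x)^{-1}S_F(\varphi)=S_F(\varphi(s+1)).
\end{equation}
For $\varphi\neq0$ and $t\in\C$, let $m_\varphi(t):=\min_{n\in\Z}\ord_{n-t}\varphi$.
We abbreviate $m_{\Gamma_F}$ to $m_F$. If no $a_i-b_j$ is an integer, then
\begin{equation}\label{eq:m}
m_F(t)=-\#\{i\mid a_i\equiv t\},
\end{equation}
and this minimum is reached for all $n\ll0$ or for all $n\gg0$.

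\begin{lemma}\label{lem:orders}
The $D$-module generated by nonzero elements $S_F(\varphi_1),\dots,S_F(\varphi_r)$
consists of the $S_F(\psi)$, with $\psi\in\C(s)\Gamma_F$, such that
$\ord_{-t}\psi\geq\min_im_{\varphi_i}(t)$ for all $t\in\C$.
\end{lemma}

\begin{proof}
By \eqref{eq:mellin}, this module corresponds to the $\C[s]$-module spanned by the
integer translates of the $\varphi_i$, whose elements satisfy the inequalities.
Conversely, let $\psi$ satisfy them. For each of the finitely many poles of
$\psi/\varphi_1$, choose a translate whose order there is at most that of $\psi$.
Together with $\varphi_1$, these translates span a fractional ideal which contains
$\psi$ locally at every point. So it contains $\psi$.
\end{proof}

\subsection{Primitives and Residues}
Let $u$ be a symbol. We write $\Gamma_u,S_u,m_u$ for the objects attached to $f_u$;
the function $\Gamma_u$ does not depend on $\mu_u$. Let $H_u:=M_u/\theta M_u$, and
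let $[w]$ be the class in $H_u$ of $w\in\spn{f_u}$. For $t\in\Q$, let $H_{u,t}$ be the
image of $x^tDf_u$ in $H_u$. It depends only on $t$ modulo $\Z$.

\begin{lemma}\label{lem:res}
The $H_{u,t}$, for $t\in\Q/\Z$, are linearly independent lines. A coordinate on
$H_{u,t}$ is given by
\[
\res_{u,t}\big(x^tS_u(\varphi)\big):=\lim_{s\to-t}(s+t)^{-m_u(t)}\varphi(s),
\]
and we have $\res_{u,t+1}=\mu_u\res_{u,t}$.
\end{lemma}

\begin{proof}
Let $\Lambda\subset M_u$ consist of the elements whose coordinates in the basis
$(\theta^jf_u)_{j<q_u}$ have no pole on $\C^*$. It is the direct sum of the images of
the spaces $x^tDf_u$, for $t\in\Q/\Z$, and each of these is stable under $\theta$. As
$L_u$ has no singularity on $\C^*$, applying $\theta$ raises the order of any pole
there. Hence $\Lambda\cap\theta M_u=\theta\Lambda$. Now
$\vartheta(x^tS_u(\varphi))=x^tS_u((s+t)\varphi)$, so Lemma~\ref{lem:orders} shows that
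$\theta(x^tDf_u)$ is the kernel of the nonzero linear form $\res_{u,t}$. The last
formula follows from $x^tS_u(\varphi)=\mu_ux^{t+1}S_u(\varphi(s+1))$.
\end{proof}

\subsection{The Symbols of a Function}

\begin{definition}\label{def:symbols}
Let $F=F(a;b;\lambda)$. Reduce $a$ and $b$ modulo $\Z$ and cancel their common
elements in pairs, to get disjoint multisets $A^\circ,B^\circ$. Let $d$ be the number
of translations of $\Q/\Z$ preserving both. Then $A^\circ,B^\circ$ are the preimages of
multisets $A,B$ under multiplication by $d$. The \emph{symbols of $F$} are the $d$
triples $(A,B,\mu)$ with $\mu^d=\lambda$.

We call $F$ \emph{minimal} if no difference $a_i-b_j$ lies in $\Z_{\geq0}$.
\end{definition}

\begin{proposition}\label{prop:dec}
Let $u$ run through the symbols of $F$. There are integers $e(t)\geq0$, almost all
zero, and elements $g_t\in\spn F$, indexed by $t\in\Q\cap[0,1)$, with the following
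properties.
\begin{enumerate}
\item $\spn F=\sum_u\spn{f_u}+\sum_t\sum_{l<e(t)}\K\,\theta^lg_t$.
\item The element $w_t:=\theta^{e(t)}g_t$ is a sum $\sum_uw_{t,u}$, where
$w_{t,u}\in\spn{f_u}$, $[w_{t,u}]\in H_{u,dt}$ and $\res_{u,dt}(w_{t,u})=1$.
\item If $F$ is minimal, then
$e(t)=\min\big(\#\{i\mid a_i\equiv t\},\#\{j\mid b_j\equiv t\}\big)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Lift $A^\circ,B^\circ$ to $(0,1]$ and let $F^\circ:=F(A^\circ;B^\circ;\lambda)$. The
multiplication formula shows that $\Gamma_{F^\circ}(s)$ is a constant multiple of
$d^{ks}\Gamma_u(ds)$. The variable $x_u$ attached to $k_u=k/d$ satisfies $x_u^d=d^kx$.
Hence $F^\circ=\frac1d\sum_uf_u$. The simple modules $M_u$ are pairwise
non-isomorphic, so $\spn{F^\circ}=\sum_u\spn{f_u}$.

The quotient $\Gamma_F/\Gamma_{F^\circ}$ is rational, and the minimum defining
$m_{F^\circ}(t)$ is reached infinitely often. Therefore
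$e(t):=m_{F^\circ}(t)-m_F(t)$ is nonnegative. It vanishes unless some $a_i\equiv t$.
Choose $N\in\Z$ such that $\chi_t(s):=\Gamma_{F^\circ}(s+N)$ has order
$m_{F^\circ}(t)$ at $-t$, and let $\psi_t:=\chi_t/(s+t)^{e(t)}$. By
Lemma~\ref{lem:orders}, the series $F^\circ$ and $S_F(\psi_t)$, for $e(t)>0$, generate
the same $D$-module as $F$. Let $g_t$ be a representative of $x^tS_F(\psi_t)$. Modulo
$\K$, the element $w_t$ is a nonzero multiple of $x^tS_F(\chi_t)$, hence of
\[
\sum_ux_u^{dt}S_u\big(\Gamma_u(s+dN)\big).
\]
This proves (1). The order of $\Gamma_u(s+dN)$ at $-dt$ is $m_{F^\circ}(t)$, which
equals $m_u(dt)$ by \eqref{eq:m}. So all the terms of this sum have the same nonzero
residue, and we obtain (2) by rescaling $g_t$.

Assume that $F$ is minimal and that some $a_i\equiv t$, and let $a$ be the largest
such $a_i$. Every $b_j\equiv t$ exceeds $a$. Thus $\Gamma_F$ has at $-a$ a pole of
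order $\#\{i\mid a_i\equiv t\}$, which is the largest possible. So \eqref{eq:m} holds
for $F$ as well as for $F^\circ$, and (3) follows.
\end{proof}

\subsection{Green Forms}\label{sec:green}
Let $u=(A,B,\mu)$ and $v=u^\gamma$. For a function $y$, let $Y$ be the column
$(y,\vartheta y,\dots,\vartheta^{q-1}y)^T$, and define $Y'$ from a second function
$y'$ in the same way. By the proof of Lemma~\ref{lem:iso}, there is a matrix
$P\in\mathrm{GL}_q(\C[X^{\pm1}])$ such that
\[
\beta_{uv}(y,y'):=x^\gamma\,Y^TP(\mu x)\,Y'
\]
restricts to a nondegenerate pairing $V_u\times V_v\to\C$. The operators $L_u,L_v$
involve $\mu$ only through $\mu x$, so we may choose $P$ depending only on
$(A,B,\gamma)$. When $(\gamma-A,\gamma-B)\neq(A,B)$, we match the choices made for
these two pairs so that $\beta_{vu}(y',y)=\beta_{uv}(y,y')$. We set
\begin{equation}\label{eq:eta}
\eta_{uv}:=\begin{cases}
(-1)^{k\gamma+2\sum a_i-2\sum b_j+k+1}&\text{if }(\gamma-A,\gamma-B)=(A,B),\\
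1&\text{otherwise.}
\end{cases}
\end{equation}
Here $a,b$ are lifts of $A,B$. The exponent is an integer whose parity does not
depend on the lifts. For even $k$, the next lemma is the parity rule of
\cite[\S3.4]{Ka}.

\begin{lemma}\label{lem:sign}
We have $\beta_{vu}(y',y)=\eta_{uv}\beta_{uv}(y,y')$ for all $y,y'$.
\end{lemma}

\begin{proof}
Only the first case of \eqref{eq:eta} needs a proof. The two forms are proportional
by Schur's lemma, and we may compare them on formal solutions. Let $y$ be as in
\eqref{eq:formal}. The substitution $z\mapsto-z$ exchanges $L_u$ and $L_v$, so
$y':=e^{-\xi z}z^\sigma h(-1/z)$ solves $L_v$. The constant $\beta_{uv}(y,y')$ is
nonzero, since $y$ is orthogonal to the formal solutions of every other frequency.
Write it as $z^{k\gamma+2\sigma}R(1/z)$, with $R$ a Laurent series, which must be a
monomial. The same matrix $P$ defines both forms, so
$\beta_{vu}(y',y)=z^{k\gamma+2\sigma}R(-1/z)$. The ratio is $(-1)^{k\gamma+2\sigma}$.
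\end{proof}

Let $R_{uv}\in x^\gamma D$ be the operator $y\mapsto k\rho_v\,x^\gamma Y^TP(\mu x)e_q$,
where $e_q$ is the last vector of the standard basis, and let $h_{uv}:=R_{uv}f_u$.
Differentiation gives \emph{Green's formulas}
\begin{equation}\label{eq:green}
\theta\beta_{uv}(y,f_v)=R_{uv}\,y\quad(y\in V_u),\qquad
\theta\beta_{uv}(f_u,f_v)=h_{uv}+\eta_{uv}h_{vu}.
\end{equation}

\begin{lemma}\label{lem:kappa}
We have $[h_{uv}]\in H_{u,\gamma}$. The number $\res_{u,\gamma}(h_{uv})$ depends only on
$(A,B,\gamma)$, and it vanishes if and only if $v$ is homogeneous, that is, if and
only if $\gamma\in B$.
\end{lemma}

\begin{proof}
The independence of $\mu$ follows from \eqref{eq:mellin}. If $v$ is homogeneous, then
$R_{uv}=0$. Let $v$ be inhomogeneous and suppose that $[h_{uv}]=0$. Then there is
$R'\in\K[\theta]$, of order less than $q$, with $R_{uv}y=\theta R'y$ on $V_u$. By
\eqref{eq:green}, $y\mapsto\beta_{uv}(y,f_v)-R'y$ is a linear form on $V_u$ with values
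in $\C$. It thus equals $\beta_{uv}(\cdot,y')$ for some $y'\in V_v$. The identity
$\beta_{uv}(y,f_v-y')=R'y$ on $V_u$ shows that $f_v-y'\in\K$.

So $L_vr=\rho_v\neq0$ has a solution $r\in\K$. It has no pole on $\C^*$, so it is a
finite sum of rational powers of $x$. Keeping the integral powers, we may assume that
$r=\sum_{n_0\leq n\leq n_1}r_nx^n$ with $r_{n_0}r_{n_1}\neq0$. No denominator parameter
of $f_v$ is an integer, so $x^{n_0}$ occurs in $L_vr$ and $n_0=0$. The numerator
parameters are positive, so $x^{n_1+1}$ occurs in $L_vr$ too. This is a contradiction.
\end{proof}

Let $\CU$ be a finite set of symbols. We denote by $\CC$ the space of families
$c=(c_{uv})$ of complex numbers, indexed by the ordered pairs of opposite symbols of
$\CU$, such that $c_{vu}=\eta_{uv}c_{uv}$. Pairs with $u=v$ are allowed. The
\emph{Green form} of $c\in\CC$ and its derivative are
\begin{equation}\label{eq:Q}
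Q_c:=\frac12\sum_{(u,v)}c_{uv}\,\beta_{uv}(f_u,f_v),\qquad
\theta Q_c=\sum_{(u,v)}c_{uv}\,h_{uv}.
\end{equation}

\section{The Criterion and Some Examples}\label{sec:crit}

\subsection{The Criterion}
We need three product formulas. They are due to Kummer, Ramanujan (see \cite{Ba}) and
Henrici \cite{He}. With $\omega:=e^{2\pi i/3}$, they read
\begin{gather}
{}_1F_1(a;2a;X)=e^{X/2}\,{}_0F_1\big(;a+\tfrac12;\tfrac{X^2}{16}\big),
\label{eq:kummer}\\
\prod_{\pm}{}_0F_2(;a,b;\pm X)={}_3F_8\left(
\begin{matrix}\frac{a+b-1}3,\frac{a+b}3,\frac{a+b+1}3\\[2pt]
a,b,\frac a2,\frac{a+1}2,\frac b2,\frac{b+1}2,\frac{a+b-1}2,\frac{a+b}2\end{matrix}
;-\frac{27X^2}{64}\right),\label{eq:rama}\\
\prod_{j=0}^2{}_0F_1(;b;\omega^jX)={}_2F_7\left(
\begin{matrix}\frac{2b-1}4,\frac{2b+1}4\\[2pt]
b,\frac b3,\frac{b+1}3,\frac{b+2}3,\frac{2b-1}3,\frac{2b}3,\frac{2b+1}3\end{matrix}
;\frac{64X^3}{729}\right).\label{eq:henrici}
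\end{gather}
In the notation \eqref{eq:F}, each of these series has the additional denominator
parameter $1$.

\begin{definition}\leavevmode
\begin{itemize}
\item A symbol is \emph{exceptional} if it is parallel to a symbol $(A,B,\mu)$ whose
multisets are, for some $a,b\in\Q$, the numerator and denominator parameters
(including $1$) on the right of \eqref{eq:rama} or of \eqref{eq:henrici}.
\item The symbols $(\{a\},\{0,2a\},\mu)$ and
$(\varnothing,\{0,\frac12+\varepsilon a\},\mu^2/4)$ form a \emph{Kummer pair}, which is
\emph{positive} if $\varepsilon=1$ and \emph{negative} if $\varepsilon=-1$. Its
\emph{weight} is $\mu/2$.
\item A \emph{complete set} is a set of $q$ distinct, pairwise parallel, homogeneous
symbols $u$ with $q_u=q$. Its \emph{weight} is their common value $\tau_u$.
\end{itemize}
\end{definition}

Let $F_1,\dots,F_r$ be series \eqref{eq:F}. Let $\CU_i$ be the set of symbols of $F_i$,
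let $d_i:=|\CU_i|$ and $\CU:=\bigcup_i\CU_i$. Let $\CU_0\subset\CU$ be the set of
homogeneous symbols. For every $i$, and every $t\in\Q\cap[0,1)$ which is
\emph{not congruent to a denominator parameter of $F_i$}, we consider the following
equation on $c\in\CC$:
\begin{equation}\label{eq:system}
\sum_{u\in\CU_i}\mu_u^{\,m}\,c_{u,u^\gamma}=0,\qquad
\text{where } d_it=m+\gamma,\quad m\in\Z,\quad0\leq\gamma<1.
\end{equation}
Terms with $u^\gamma\notin\CU$ are omitted, so this is a finite linear system.

\begin{theorem}\label{thm:main}
The functions $F_i^{(j)}$, for $1\leq i\leq r$ and $0\leq j<q_i$, are algebraically
independent over $\C(z)$ if and only if the following four conditions hold.
\begin{enumerate}
\item[(C1)] Each $F_i$ is minimal, and the sets $\CU_i$ are pairwise disjoint.
\item[(C2)] The only solution $c\in\CC$ of the equations \eqref{eq:system} is $c=0$.
\item[(C3)] The set $\CU_0$ contains no exceptional symbol and no positive Kummer pair.
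\item[(C4)] The weights of the complete sets and of the negative Kummer pairs
contained in $\CU_0$ form a family which is linearly independent over $\Q$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:simple}
Suppose that each $F_i$ has a single symbol $u_i$ and that (C1) holds. Then (C2) says
the following: if $u_j=u_i^\gamma$ and if $\gamma$ is congruent both to a denominator
parameter of $F_i$ and to one of $F_j$, then $i=j$ and $\eta_{u_iu_i}=-1$.
\end{remark}

\subsection{The ``Bessel--Struve'' Example}\label{sec:bs}
We have $J_0=F(\varnothing;1,1;-1)$ and
$\pi\mathbf H_0=2zF(\varnothing;\frac32,\frac32;-1)$, while
\[
\int_0^zJ_0=z\,F(\tfrac12;1,1,\tfrac32;-1),\qquad
\pi\int_0^z\mathbf H_0=z^2F(1;2,\tfrac32,\tfrac32;-1).
\]
The two Bessel series have the symbol $u=(\varnothing,\{0,0\},-1)$ and the two Struve
series have the symbol $v=u^{1/2}$. We find $\eta_{uu}=\eta_{vv}=-1$. Take one series
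of each kind. Then (C1), (C3) and (C4) hold. By Remark~\ref{rem:simple}, (C2) fails
exactly when the Bessel series is the integral of $J_0$; the relation is then
\eqref{eq:struve}. In particular, $J_0$, $J_1$, $\mathbf H_0$, $\mathbf H_1$ and
$\int_0^z\mathbf H_0$ are algebraically independent.

\subsection{An Imprimitive Example}
Let $t\in\Q_{>0}$ with $t\not\equiv\frac16,\frac23$, and let
\[
F=F(t;t+1,\tfrac16,\tfrac23;1)=\sum_{n\geq0}\frac t{t+n}\,\frac{z^{2n}}{(1/3)_{2n}} .
\]
Here $d=2$ and the symbols are $u_\pm=(\varnothing,\{\frac13\},\pm1)$. They are
inhomogeneous and opposite, with $\gamma=\frac23$ and $\eta=1$, so $\CC$ is a line.
The equation \eqref{eq:system} at $\frac56$ reads $c-c=0$. The one at $\frac13$ reads
$c+c=0$, and it is present unless $t\equiv\frac13$. Hence $F,F',F''$ are algebraically
dependent if and only if $t\equiv\frac13$.

\section{The Inhomogeneous Equations and the Integrals}\label{sec:unip}

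In this section, $\CU$ is any finite set of symbols. We write
$\CU=\CU_0\sqcup\CU_1$, where $\CU_0$ consists of the homogeneous ones. Accordingly,
$\CC=\CC_0\oplus\CC_1$, where the families in $\CC_0$ are supported on
$\CU_0\times\CU_0$ and those in $\CC_1$ vanish there. We set
\[
W_0:=\K+\sum_{u\in\CU_0}\spn{f_u},\qquad W:=\sum_{u\in\CU}\spn{f_u}.
\]

\subsection{The First Level}
Let $K_0$ be the Picard--Vessiot extension of $\K$ for the operators $L_u$, $u\in\CU$.
Its Galois group $G$ has a faithful semisimple representation, so it is reductive.
Among the symbols which are parallel or opposite to an element of $\CU$, choose a set
$\CR$ containing one from each class of parallel symbols. For $v\in\CU$, let $v^*$ be
the element of $\CR$ opposite to $v$. By Lemma~\ref{lem:iso} and Schur's lemma, the
maps $R\otimes y\mapsto Ry$ give an embedding
\[
E:=\K\oplus\bigoplus_{u\in\CR}M_u\otimes_\C V_u\ \subset\ K_0 .
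\]
We have $W_0=\K\oplus\bigoplus_uM_u\otimes V'_u$, where $V_u'\subset V_u$ is spanned by
the images of the $f_{u'}$ with $u'\in\CU_0$ parallel to $u$. Every element of $E$ has
a class in $\bigoplus_uH_u\otimes V_u$.

\begin{lemma}\label{lem:red}
If $g\in K_0$ and $\theta g\in E$, then $g\in E$. In particular, the class of
$\theta g$ is zero, and its component in $\K$ is not a nonzero constant.
\end{lemma}

\begin{proof}
The $\C$-span $Z$ of $1$ and of the orbit $Gg$ is finite-dimensional, because
$\theta Z$ is. It is a rational $G$-module \cite[Corollary 1.38]{PS}, so
$Z=\C\oplus Z'$ with $Z'$ stable. As $\theta$ embeds $Z'$ in $E$, each irreducible
summand of $Z'$ is trivial or isomorphic to some $V_u$. The trivial ones lie in $\K$.
A linear map $V_u\to K_0$ is given by a unique operator of order less than $q_u$ over
$K_0$. If the map is equivariant, uniqueness forces the coefficients into $\K$. Hence
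$Z\subset E$.
\end{proof}

For fixed $u\in\CR$, distinct symbols $v\in\CU_1$ with $v^*=u$ correspond to distinct
values of $\gamma$. By Lemmas~\ref{lem:res} and~\ref{lem:kappa},
\begin{equation}\label{eq:indep}
\text{the classes }[h_{uv}],\text{ for }v\in\CU_1\text{ with }v^*=u,
\text{ are linearly independent in }H_u.
\end{equation}

\begin{proposition}\label{prop:first}
The functions $\ell$ and $\theta^jf_v$, for $v\in\CU_1$ and $j<q_v$, are algebraically
independent over $K_0$.
\end{proposition}

\begin{proof}
Over $K_0$, we may replace the $\theta^jf_v$ by the $\beta_{v^*v}(y,f_v)$, where $y$
runs through a basis of $V_{v^*}$. By \eqref{eq:green}, these are primitives of the
elements $h_{v^*v}\otimes y$ of $E$. Suppose that
$c\,\ell+\sum_v\beta_{v^*v}(y_v,f_v)\in K_0$, with $c\in\C$ and $y_v\in V_{v^*}$.
Lemma~\ref{lem:red} gives $c=0$ and $\sum_v[h_{v^*v}]\otimes y_v=0$. So all the $y_v$
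vanish by \eqref{eq:indep}, and we conclude with Lemma~\ref{lem:ost}.
\end{proof}

Together with Lemma~\ref{lem:iso}(3), this shows that $W/\K=\bigoplus_{u\in\CU}M_u$. So
every $w\in W$ has components $w_u\in M_u$ and a class $[w]\in\bigoplus_{u\in\CU}H_u$.

\subsection{The Second Level}
Let $K_1:=K_0(W)$. We now determine the elements of $W$ which have a primitive in
$K_1$, and we show that a Green form cannot be integrated once more.

\begin{proposition}\label{prop:second}
Let $g\in K_1$ satisfy $\theta g=Q_c+w$, with $c\in\CC_1$ and $w\in W$. Then $c=0$, and
$g\in Q_{c'}+W$ for some $c'\in\CC_1$.
\end{proposition}

\begin{proof}
Let $V:=\bigoplus_{v\in\CU_1}V_v$. By Proposition~\ref{prop:first}, each $y=(y_v)\in V$
defines a $K_0$-derivation $\partial_y$ of $K_1$ with
$\partial_y(\theta^jf_v)=\theta^jy_v$. These derivations commute with one another and
with $\theta$. Their common kernel is $K_0$, as the Wronskians of the $L_v$ are nonzero.
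Each $\sigma\in G$ extends to a differential automorphism of $K_1$ fixing the $f_v$,
$v\in\CU_1$, and then $\sigma\partial_y=\partial_{\sigma y}\sigma$. Since
$\ell\notin K_1$, a nonzero constant has no primitive in $K_1$. By Lemma~\ref{lem:sign},
\begin{equation}\label{eq:hess}
\partial_y\partial_{y'}Q_c=\sum_{u,v\in\CU_1}c_{uv}\,\beta_{uv}(y_u,y'_v)\in\C .
\end{equation}
By Schur's lemma and Lemma~\ref{lem:iso}(2), every $G$-invariant symmetric bilinear form
on $V$ arises in this way from an element of $\CC_1$.

\smallskip\noindent\textbf{Step 1: $c=0$.}
The constant \eqref{eq:hess} has the primitive $\partial_y\partial_{y'}g$. So it is zero,
$c$ vanishes on $\CU_1\times\CU_1$, and $b(y,y'):=\partial_y\partial_{y'}g$ is constant.
Now
\[
\nu(y):=\partial_yQ_c=\sum_{u\in\CU_0,\,v\in\CU_1}c_{uv}\,\beta_{uv}(f_u,y_v)
\]
is constant as well. For $\sigma\in G$ we have $\sigma w-w\in K_0$, and therefore
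\begin{equation}\label{eq:sigma}
\theta\,\partial_{\sigma y}(\sigma g-g)=\nu(y)-\nu(\sigma y).
\end{equation}
The right-hand side must vanish. Thus $\nu$ is $G$-invariant, and $\nu=0$ because $V$
has no trivial constituent. By Lemma~\ref{lem:iso}(3), the linear forms
$\beta_{uv}(f_u,\cdot)$ on $V_v$, for $u\in\CU_0$ opposite to $v$, are independent.
Hence $c=0$.

\smallskip\noindent\textbf{Step 2: the quadratic part of $g$.}
By \eqref{eq:sigma}, $\partial_{\sigma y}(\sigma g-g)$ is constant. Applying
$\partial_{\sigma y'}$, we get $b(y,y')=b(\sigma y,\sigma y')$. So $b$ is of the form
\eqref{eq:hess}. The derivative of a Green form lies in $W$, so we may subtract one from
$g$ and assume that $b=0$. Then $\partial_yg\in K_0$ for all $y$.

\smallskip\noindent\textbf{Step 3: the linear part of $g$.}
For $v\in\CU_1$ and $y\in V_v$, we have $\theta\partial_yg=w_v\otimes y\in E$.
Lemma~\ref{lem:red} shows that $w_v\in\theta M_v$. Subtracting an element of $W$ from
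$g$, we may thus assume that $w\in W_0$. Then $\partial_yg$ is constant, and it is linear
in $y$. Hence there are $y_v^*\in V_{v^*}$ such that
\[
g_0:=g-\sum_{v\in\CU_1}\beta_{v^*v}(y_v^*,f_v)\in K_0,\qquad
\theta g_0=w-\sum_{v\in\CU_1}h_{v^*v}\otimes y_v^* .
\]
By Lemma~\ref{lem:red}, $g_0\in E$, and $\sum_v[h_{v^*v}]\otimes y^*_v$ is the class of
$w$, which lies in $\bigoplus_uH_u\otimes V'_u$. So \eqref{eq:indep} gives
$y_v^*\in V'_{v^*}$. An isomorphism $V_{u}\to V_{v^*}$ carries $\beta_{uv}$ to a multiple
of $\beta_{v^*v}$. It follows that $g-g_0$ is a combination of the $\beta_{uv}(f_u,f_v)$
with $u\in\CU_0$ and $v\in\CU_1$, so it is the Green form of an element of $\CC_1$.
Finally $\theta g_0\in W_0$, and $E/W_0$ is a sum of nontrivial simple modules. Thus
$g_0\in W_0$.
\end{proof}

\subsection{The Transcendence Degree}

\begin{theorem}\label{thm:degree}
Let $F_1,\dots,F_r$ be arbitrary series \eqref{eq:F}, let $\CU$ be the set of their
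symbols, and let $\CW:=\sum_i\spn{F_i}$. Then
\[
\trdeg_\K\K(\CW)=\trdeg_\K\K(W_0)+\dim_\K\CW/W_0-\dim_\C\{c\in\CC_1\mid Q_c\in\CW\}.
\]
\end{theorem}

\begin{proof}
Let $K:=\K(W)$. By Proposition~\ref{prop:first}, it has transcendence degree
$\dim_\K W/W_0$ over $\K(W_0)$. By Proposition~\ref{prop:dec}, we have $W\subset\CW$, and
$\CW/W$ is spanned over $\K$ by the $\C$-vector space $N$ of its elements killed by a
power of $\theta$. Choose a $\C$-linear lift $n\mapsto\widetilde n$ from $N$ to $\CW$, and
let
\[
J(n):=\sum_{j\geq0}\frac{(-\ell)^j}{j!}\,\widetilde{\theta^jn}.
\]
Then $\theta J(n)\in W[\ell]$. So $J$ embeds $N$ in the kernel of $\theta$ on
$\K(\ell)\otimes_\K\CW/W$, and consequently $\dim_\C N=\dim_\K\CW/W$.

The sets $J(N)$ and $\CW$ generate the same field over $K(\ell)$. As $\ell$ is
transcendental over $\Omega$, this field has transcendence degree $\trdeg_KK(\CW)$ over
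$K(\ell)$, and $J(n)\in K(\ell)$ if and only if $\widetilde n\in K$. Let $N_K$ be the
$\theta$-stable space of those $n$. Lemma~\ref{lem:ost} gives
\[
\trdeg_KK(\CW)=\dim_\K\CW/W-\dim_\C N_K .
\]

Let $n\in N_K$. If $\theta n=0$, then $\widetilde n\in Q_c+W$ for some $c\in\CC_1$, by
Proposition~\ref{prop:second}. If $\theta^2n=0$, this applies to $\theta n$, so
$\theta\widetilde n\in Q_c+W$; the same proposition gives $c=0$, that is, $\theta n=0$.
Since $\theta$ is nilpotent on $N_K$, it vanishes there. Hence $N_K$ consists of the
classes of the $Q_c$ with $c\in\CC_1$ and $Q_c\in\CW$. Finally, if $c\in\CC_1$ and
$Q_c\in W$, then $[\theta Q_c]=0$. By \eqref{eq:Q} and Lemmas~\ref{lem:res}
and~\ref{lem:kappa}, $c_{uv}=0$ whenever $v\in\CU_1$, so $c=0$.
\end{proof}

\section{The Homogeneous Equations}\label{sec:hom}

\subsection{The Exceptional Symbols}
The non-classical cases of Proposition~\ref{prop:katz}(3) are analysed by tensor
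induction in \cite[Chapter 4]{Ka}. We prove the part that we need in our normalization.

\begin{lemma}\label{lem:groups}
Let $u$ be a symbol.
\begin{enumerate}
\item If $u$ is exceptional, then $G_u$ has no dense orbit in $V_u$.
\item Assume that $u$ is not exceptional. If $u$ is not opposite to itself, the derived
group of $G_u$ is $\SL(V_u)$. If $u$ is opposite to itself and $\eta_{uu}=-1$, it is
$\Sp(V_u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may replace $u$ by a parallel symbol and take $a,b>1$. Let $X$ be a suitable
multiple of $z^3$ in \eqref{eq:rama}, or of $z^2$ in \eqref{eq:henrici}. The right-hand
side then generates a module isomorphic to $M_u$. By comparison of dimensions, $M_u$ is
the tensor product of the modules generated by the factors on the left. These have
Wronskians in $\K$. So $G_u$ lies in the image of $\SL_3^2$ or of $\SL_2^3$, and it fixes
the determinant or Cayley's hyperdeterminant.

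(2) We may assume that $k_u$ is even, so that $G_u$ is semisimple. By
Lemmas~\ref{lem:iso} and~\ref{lem:sign}, $G_u$ preserves a nonzero bilinear form exactly
when $u$ is opposite to itself, and this form has parity $\eta_{uu}$. So our hypotheses
exclude the orthogonal groups of Proposition~\ref{prop:katz}(3), namely $\mathrm{SO}_q$,
$G_2$, $\mathrm{Spin}_7$, $\mathrm{PGL}_3$ and $\SL_2\times\Sp_4$. It remains to show that
$u$ is exceptional if $k_u=6$ and $G_u$ is the image of $\SL_2^3$, $\SL_2\times\SL_4$ or
$\SL_3^2$. Let $n$ be the number of factors, and write $V_u=V_1\otimes\dots\otimes V_n$.

The Galois group of $L_u$ over $\C(x)$ permutes the factors through a cyclic group, of
order $m\leq n$. The kernel of this action is the Galois group over $\C(x^{1/m})$, and it
lies in the image of $\Gm\times\prod_j\SL(V_j)$. On an affine curve, connections lift
through finite central isogenies \cite[\S2.2]{Ka}. We obtain connections $N_j$ over
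$\C[x^{\pm1/m}]$, of rank $\dim V_j$ and with trivial determinant, such that
$M_u\simeq N_1\otimes\dots\otimes N_n$ over $\K$; the remaining factor of rank one is
trivial over $\K$ because $\det M_u$ is. As $\mathrm{End}(N_j)\subset\mathrm{End}(M_u)$,
each $N_j$ is regular singular at $0$ with rational exponents, and its exponential factors
at infinity have the form $e^{\xi z}$. Let $\Xi_j$ be the multiset of these frequencies.

Let $\zeta:=e^{2\pi i/6}$. The automorphism $z^\alpha\mapsto e^{2\pi i\alpha/6}z^\alpha$ of
$\K$ fixes $L_u$. The tensor factors of an irreducible representation of a semisimple Lie
algebra are unique, and Galois groups over $\K$ are connected. So this automorphism
permutes the isomorphism classes of the $N_j$ over $\K$, and its $m$-th power fixes them.
If it fixed $N_j$, then $\Xi_j$ would be stable under $\zeta$. Having at most four
elements, $\Xi_j$ would be zero, and every frequency of $M_u$ would be multiple. This is
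false. The permutation is therefore an $n$-cycle, $m=n$, and all the $N_j$ have rank
$s:=6/n$.

The multiset $\Xi_1$ is nonzero and stable under the $s$-th roots of unity. So $N_1$ has
all slopes $1/s$ in the coordinate $z^s$. By Proposition~\ref{prop:katz}(1) and (2), it is
generated over $\K$ by a series ${}_0F_{s-1}$ with rational parameters greater than $1$,
evaluated at a multiple of $z^s$. The other $N_j$ are generated by its images under
$z\mapsto\zeta^jz$. The product $\Phi$ of these $n$ series generates a nonzero quotient of
the simple module $M_u$, so $\spn\Phi/\K\simeq M_u$. Now $\Phi$ is given by
\eqref{eq:rama} or \eqref{eq:henrici}. If $v$ is a symbol of $\Phi$, then
$M_v\simeq M_u$ by Proposition~\ref{prop:dec}(1). Thus $q_v=q_u$, so
Definition~\ref{def:symbols} involves no cancellation for $\Phi$ and has $d=1$. As $u$ is
parallel to $v$, it is exceptional.
\end{proof}

\subsection{Several Homogeneous Symbols}
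We use the Goursat--Kolchin--Ribet argument, as in \cite{Ko,BBH} and \cite[\S1.8]{Ka}, and
we compare modules through their frequencies, as in \cite{Ka,FJ}.

\begin{proposition}\label{prop:hom}
The functions $\theta^jf_u$, for $u\in\CU_0$ and $j<q_u$, are algebraically independent
over $\K$ if and only if $\CC_0=0$ and conditions \textup{(C3)} and \textup{(C4)} hold.
\end{proposition}

\begin{proof}
If $c\in\CC_0$ is nonzero, then $Q_c$ is a nonzero quadratic form in these functions, and
its value is constant. If $u\in\CU_0$ is exceptional, then the $\theta^jf_u$ are dependent
by Lemma~\ref{lem:groups}(1) and \S\ref{sec:pv}. Next, let
\[
u_\pm:=(\{\pm a\},\{0,\pm2a\},\mu),\qquad v:=(\varnothing,\{0,\tfrac12+a\},\mu^2/4),
\qquad0<a<1 .
\]
Take $X=\mu z$ in \eqref{eq:kummer}, and let $\Phi$ be either of the two hypergeometric
series there. The only nontrivial simple submodule of $\spn\Phi$ is $\K[\theta]\Phi$. So
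Proposition~\ref{prop:dec}(1) gives
\begin{equation}\label{eq:pair}
\K[\theta]f_{u_+}=e^{\mu z/2}\,\K[\theta]f_v .
\end{equation}
The four functions attached to a positive Kummer pair thus have transcendence degree at
most $3$. From now on, we assume (C3) and $\CC_0=0$. The latter means that no two distinct
elements of $\CU_0$ are opposite, and that $\eta_{uu}=-1$ if $u\in\CU_0$ is opposite to
itself.

\smallskip\noindent\textbf{Step 1: linked symbols.}
Let $N_u$ be the twist of $M_u$ with solution space $e^{-\tau_uz/q_u}V_u$. Its determinant
is trivial. For $u\in\CU_0$, its Galois group is $\SL_{q_u}$ or $\Sp_{q_u}$, by
Lemma~\ref{lem:groups}(2). Say that $u,u'\in\CU_0$ are \emph{linked} if $u=u'$, or if
$q_u\geq2$ and $N_{u'}$ is isomorphic to $N_u$ or to $N_u^*$. We claim that each class of
linked symbols consists of parallel symbols or is a negative Kummer pair.

Let $u,u'$ be any symbols of rank $q\geq2$ with $N_u\simeq N_{u'}$. If $\tau_u=\tau_{u'}$,
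they are parallel. Otherwise, one of them has $k=1$, hence has the frequency $0$ with
multiplicity $q-1$, and the frequencies of the other are obtained by a nonzero
translation. Nonzero frequencies are simple, so $q=2$. If moreover $k_u=k_{u'}=1$, then
$\mu_{u'}=-\mu_u$, and $M_{u'}\simeq M_u^*$ since $N_u$ is self-dual. We may apply this
after replacing $u'$ by an opposite symbol. Thus two linked symbols are parallel or
opposite, unless they have rank $2$ and different $k$. As $\CC_0=0$, they are in fact
parallel, apart from this exception.

In the exceptional situation, the symbol with $k=2$ can be written as $v$ above, where
$\mu$ is the third entry of the other symbol $u$; this follows from the frequencies. By
\eqref{eq:pair}, $M_u\simeq M_{u_+}$. The homogeneous symbols parallel to $u_+$ are $u_+$
and $u_-$. Condition (C3) excludes $u_+$, so $u=u_-\neq u_+$. The class contains no third
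symbol: it would be parallel to $u_-$, hence equal to $u_+$, or parallel to $v$, hence
opposite to $v$. Conversely, a negative Kummer pair is linked. This proves the claim.

\smallskip\noindent\textbf{Step 2: the Galois group.}
For each class $\mathcal L$, choose one of its modules $N_u$. Let $V_{\mathcal L}$ be its
solution space and $S_{\mathcal L}$ its Galois group. Let $T$ be the Galois group of the
exponentials $e^{\tau_uz/q_u}$, $u\in\CU_0$, which is a torus. Let $\widetilde G$ be the
Galois group of all these equations together. Up to duality, the standard representation
of $\mathfrak{sl}_q$ or $\mathfrak{sp}_q$ is its only nontrivial representation of least
dimension. As $\widetilde G$ is connected, the maps from its Lie algebra onto those of the
nontrivial $S_{\mathcal L}$ therefore have distinct kernels. Hence
$\widetilde G=T\times\prod_{\mathcal L}S_{\mathcal L}$.

\smallskip\noindent\textbf{Step 3: the orbit.}
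For $u\in\mathcal L$, the module $\K[\theta]f_u$ is generated by $e^{\tau_uz/q_u}y_u$ for
some $y_u\in V_{\mathcal L}$. The $y_u$, $u\in\mathcal L$, are linearly independent, by
Lemma~\ref{lem:iso}(3) and \eqref{eq:pair}. By \S\ref{sec:pv}, our functions are
algebraically independent if and only if the tuple $(e^{\tau_uz/q_u}y_u)_u$ has a dense
$\widetilde G$-orbit in $\bigoplus_{\mathcal L}\bigoplus_{u\in\mathcal L}
e^{\tau_uz/q_u}V_{\mathcal L}$.

Let $q:=\dim V_{\mathcal L}$. If $S_{\mathcal L}=\Sp_q$ with $q\geq4$, then
$|\mathcal L|=1$, since parallel symbols are then opposite. So the
$S_{\mathcal L}$-orbit of $(y_u)_{u\in\mathcal L}$ is dense when $|\mathcal L|<q$. When
$|\mathcal L|=q$, it is a nonzero level set of the determinant. This second case occurs
exactly when $\mathcal L$ is a complete set or a negative Kummer pair. The torus $T$ acts on
this determinant as it acts on $e^{\tau z}$, where $\tau=\sum_{u\in\mathcal L}\tau_u/q$ is
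the weight of $\mathcal L$. The orbit is therefore dense if and only if these characters of
$T$ are multiplicatively independent, which is (C4).
\end{proof}

\section{Proof of the Criterion and Application to Values}\label{sec:proof}

We keep the notation of \S\ref{sec:crit} and \S\ref{sec:unip}. Let $e_i(t)$, $g_{i,t}$ and
$w_{i,t}$ be given by Proposition~\ref{prop:dec} for $F_i$.

\begin{lemma}\label{lem:system}
Assume \textup{(C1)}. Then $\dim_\K\CW/\K=\sum_iq_i$. For $c\in\CC$, we have $Q_c\in\CW$ if
and only if $c$ satisfies the equations \eqref{eq:system}.
\end{lemma}

\begin{proof}
Fix $i$ and $\gamma\in\Q\cap[0,1)$, and use the coordinates $\res_{u,\gamma}$ on
$H_{i,\gamma}:=\bigoplus_{u\in\CU_i}H_{u,\gamma}$. For $t=(m+\gamma)/d_i$, with
$0\leq m<d_i$, the class $[w_{i,t}]$ is the vector $(\mu_u^{-m})_{u\in\CU_i}$, by
Proposition~\ref{prop:dec}(2) and Lemma~\ref{lem:res}. These $d_i$ vectors form a basis of
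$H_{i,\gamma}$. The coefficient of $[w_{i,t}]$ in a vector $(\xi_u)$ is
$\frac1{d_i}\sum_u\mu_u^m\xi_u$. As the $\CU_i$ are disjoint, all the $[w_{i,t}]$ are
linearly independent.

It follows that the elements $\theta^{e_i(t)-1}g_{i,t}$, for $e_i(t)>0$, are $\C$-linearly
independent modulo $W$. They are the last vectors of the Jordan chains
$(\theta^lg_{i,t})_{l<e_i(t)}$ in the space $N$ from the proof of Theorem~\ref{thm:degree}.
So these chains are linearly independent over $\C$. They span $\CW/W$ over $\K$, and
$\dim_\C N=\dim_\K\CW/W$, so they form a basis of both spaces. By
Proposition~\ref{prop:dec}(3), we have $\sum_{u\in\CU_i}q_u+\sum_te_i(t)=q_i$. This proves
the first assertion.

We next show that $Q_c\in\CW$ if and only if $[\theta Q_c]$ lies in the span of the
$[w_{i,t}]$ with $e_i(t)>0$. If $Q_c\in\CW$, its class in $\CW/W$ is killed by $\theta$, so
it is a combination of the $\theta^{e_i(t)-1}g_{i,t}$, and we differentiate. Conversely, the
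condition provides $g\in\CW$ with $\theta(Q_c-g)\in\K$. For some $n$, the function $Q_c-g$ is
then a meromorphic function of $z^{1/n}\in\C$ with rational derivative. So it lies in $\K$.

Let $(A,B,\mu_u)$ be the symbols of $F_i$. By \eqref{eq:Q} and Lemma~\ref{lem:kappa}, the
component of $[\theta Q_c]$ in $H_{i,\gamma}$ is $\kappa\cdot(c_{u,u^\gamma})_u$, where
$\kappa=0$ if and only if $\gamma\in B$. Hence $Q_c\in\CW$ if and only if
$\sum_u\mu_u^mc_{u,u^\gamma}=0$ for all $i$ and all $t=(m+\gamma)/d_i$ such that $e_i(t)=0$
and $\gamma\notin B$. Now $\gamma\notin B$ means $t\notin B^\circ$. By
Proposition~\ref{prop:dec}(3), the two conditions on $t$ together say that no denominator
parameter of $F_i$ is congruent to $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $F_i$ has parameters with $a-b\in\Z_{\geq0}$, then $(a)_n/(b)_n$ is a polynomial in $n$.
So $F_i$ lies in $\spn{F}$ for a series $F$ of order $q_i-1$, and $\dim_\K\spn{F_i}/\K<q_i$.
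If $F_i$ and $F_j$ have a common symbol $u$, with $i\neq j$, then
$f_u\in\spn{F_i}\cap\spn{F_j}$. In both cases $1$ and the functions \eqref{eq:family} are
linearly dependent. So (C1) is necessary, and we now assume it.

By Theorem~\ref{thm:degree} and Lemma~\ref{lem:system}, the difference
$\sum_iq_i-\trdeg_\K\K(\CW)$ is the sum of the two nonnegative integers
\[
\sum_{u\in\CU_0}q_u-\trdeg_\K\K(W_0)\qquad\text{and}\qquad
\dim_\C\{c\in\CC_1\mid c\text{ satisfies }\eqref{eq:system}\}.
\]
By Proposition~\ref{prop:hom}, the first one vanishes if and only if $\CC_0=0$ and (C3) and
(C4) hold. Every $c\in\CC_0$ satisfies \eqref{eq:system}, because $Q_c$ is constant. So (C2)
holds if and only if $\CC_0=0$ and the second integer vanishes. The theorem follows.
\end{proof}

\begin{corollary}\label{cor:values}
Let $F_i=F(a^{(i)};b^{(i)};\lambda_i)$, for $1\leq i\leq r$, be hypergeometric
$E$-functions, with $k_i=q_i-p_i$. Let $\alpha_1,\dots,\alpha_r$ be nonzero algebraic
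numbers. The numbers $F_i^{(j)}(\alpha_i)$, for $0\leq j<q_i$, are algebraically independent
over $\Q$ if and only if the series $F(a^{(i)};b^{(i)};\lambda_i\alpha_i^{k_i})$ satisfy
\textup{(C1)--(C4)}.
\end{corollary}

\begin{proof}
These series are the $F_i(\alpha_iz)$. Together with $1$ and their derivatives of order less
than $q_i$, they are $E$-functions solving a linear system over $\overline\Q(z)$ with no pole
at $z=1$. By the Siegel--Shidlovskii theorem \cite{Sh}, the transcendence degree of their
values at $1$ over $\Q$ equals that of the functions over $\C(z)$.
\end{proof}

For instance, \S\ref{sec:bs} shows that $J_0(\alpha)$, $J_1(\alpha)$,
$\pi\mathbf H_0(\alpha)$, $\pi\mathbf H_1(\alpha)$ and $\pi\int_0^\alpha\mathbf H_0$ are
algebraically independent for every algebraic $\alpha\neq0$.

\end{document}
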